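\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\id}{{\rm id}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Res}{\operatorname{Res}}
\def\endpf{\hfill$\blacksquare$\medskip}

\begin{document}

\title[Integrability from commutativity]
{Integrability from commutativity:\\ two Hamiltonian flows or two symplectic maps suffice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suris showed that multi-time Lagrangian 1-forms describe systems of commuting Hamiltonian flows and of commuting symplectic maps, and asked for general conditions under which commuting maps are integrable. We give such a condition for both flows and maps, near an invariant torus or a fixed point: the resonances of the members of the system should have no common hypersurface. This holds for a generic \emph{pair} of normal forms in any number $N\ge 2$ of degrees of freedom. We prove that every small commuting perturbation of such an integrable system has $N$ integrals in involution on a full neighborhood, with no Diophantine assumptions. In particular, two analytic Hamiltonians in involution are completely integrable near a common equilibrium as soon as their Birkhoff normal forms of order four satisfy an explicit open and dense condition. We verify the hypothesis for the first two flows of the periodic Toda lattice and for pairs of its B\"acklund transformations.
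\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Much of the theory of discrete integrable systems rests on the principle that compatibility is the source of integrability. Veselov \cite{Ves} proposed to call a map integrable if it commutes with another, independent map. Multi-dimensional consistency extends this idea to lattice equations, and the Lagrangian multiforms of Lobb and Nijhoff \cite{LN} give it a variational form; see also \cite{BPS}.

For classical mechanics, the variational theory was worked out by Suris \cite{S}. He proved that the multi-time Euler--Lagrange equations of a Lagrangian 1-form amount to a system of $m$ commuting Hamiltonian flows or, in discrete time, of $m$ commuting symplectic maps. This leaves the principle itself unproved. Liouville integrability in $N$ degrees of freedom requires $N$ integrals. Commuting flows supply at most $m$ of them, and commuting maps come with none. The search for general conditions which make commuting symplectic maps integrable is singled out in the introduction of \cite{S} as an important and difficult problem.

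Some condition is needed, since a non-integrable system may have a circle symmetry, or may be a direct product. In these examples the commuting members have hypersurfaces of resonant tori in common. We show that, near a torus or a fixed point, the absence of such hypersurfaces, in rational and irrational directions alike, implies complete integrability. The number of commuting members need not grow with the dimension: \emph{two generically suffice, whatever $N\ge2$ is}.

Let us compare this with earlier work. R\"ussmann \cite{R}, Vey \cite{Vey}, Ito \cite{I} and Zung \cite{Z} proved convergence of the Birkhoff normalization assuming that $N$ integrals are given. Here the integrals are the conclusion. Stolovitch \cite{St} allows fewer commuting vector fields, but requires an arithmetic condition and a normal form lying in the module spanned by the linear parts; for $m<N$ this excludes a non-degenerate twist. Nekhoroshev \cite{Ne} obtains from $m$ integrals families of $m$-dimensional tori. Closest to our theorems on maps are the rigidity results of Chen, Damjanovi\'c and Petkovi\'c \cite{CDP} for commuting maps of the two-dimensional cylinder, and of Damjanovi\'c, Fayad and Saprykina \cite{DFS} for parabolic affine $\Z^2$-actions on tori. Both rely on Diophantine conditions. We know of no earlier theorem which derives Liouville integrability in arbitrary dimension from a generic commuting pair.

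The mechanism is a converse of Poincar\'e's non-integrability argument \cite{P}. If $h_1(I)+f_1$ and $h_2(I)+f_2$ are in involution, then to first order their Fourier coefficients satisfy
\[
\la k,\nabla h_1\ra f_{2,k}=\la k,\nabla h_2\ra f_{1,k}.
\]
If the two divisors are coprime as functions of the actions $I$, then $f_{1,k}$ is divisible by $\la k,\nabla h_1\ra$, and the small denominator cancels. Coprimality plays a similar, purely algebraic, role in the work of Sanders and Wang \cite{SW} on evolution equations for which one symmetry implies infinitely many. The use of commutativity to solve the linearized equations of a Newton scheme up to a quadratic error is due to Moser \cite{M}; see also \cite{DK}. Our main new ingredient is an approximate division theorem, Lemma \ref{lem: division}, with estimates that are polynomial in the loss of domain, uniform in $k$, and stable under changes of the integrable part.

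Sections \ref{sect: cont results} and \ref{sect: cont proofs} contain the statements and proofs for flows. Sections \ref{sect: discr results} and \ref{sect: discr proofs} do the same for maps, which we interpolate by commuting flows depending periodically on a multi-time. For a single map, analytic interpolation was carried out by Kuksin and P\"oschel \cite{KP}. In Section \ref{sect: Toda} we check our hypothesis for the two examples of \cite{S}, the Toda flows and their B\"acklund transformations.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Main results in the continuous time case}
\label{sect: cont results}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $N\ge2$. Points of the phase space are denoted by $z=(x,p)$, and $\{f,g\}=\la f_p,g_x\ra-\la f_x,g_p\ra$, where $\la\cdot,\cdot\ra$ is complex bilinear. We treat two models in parallel. Each has actions $I=(I_1,\ldots,I_N)$ and a distinguished set $Z$.
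\begin{itemize}
\item[(T)] $(x,p)=(\theta,I)\in(\C/2\pi\Z)^N\times\C^N$, and $Z$ is the real torus $\{\im\theta=0,\ I=0\}$.
\item[(P)] $(x,p)\in\C^{2N}$, $I_j=(x_j^2+p_j^2)/2$, and $Z$ is the point $0$.
\end{itemize}
Unless stated otherwise, functions are holomorphic and need not be real. Thus (P) covers hyperbolic points as well as elliptic ones. A map $\Phi$ is \emph{exact symplectic} if $\Phi^*\vartheta-\vartheta$ is exact, where $\vartheta=\la p,dx\ra$.

Hamiltonians $H_1,\ldots,H_m$ \emph{commute} if their flows do, that is, if all $\{H_\alpha,H_\beta\}$ are constant. They are \emph{normalizable} if there is a symplectic diffeomorphism $\Phi$ between two neighborhoods of $Z$ such that all $H_\alpha\circ\Phi$ depend on $I$ only. In that case the functions $I_j\circ\Phi^{-1}$ are $N$ independent common integrals in involution, so the system is Liouville integrable near $Z$. Moreover $\{H_\alpha,H_\beta\}=0$, which by \cite[Theorem 3]{S} says that the Lagrangian 1-form is closed on solutions.

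\begin{definition}
Let $h=(h_1,\ldots,h_m)$ be convergent or formal power series in $I$, and $\omega_\alpha=\nabla h_\alpha$. We call $h$ \emph{coprime} if, for every $k\in\R^N\setminus\{0\}$, the series
\[
\la k,\omega_1(I)\ra,\ \ldots,\ \la k,\omega_m(I)\ra
\]
have no common non-invertible factor.
\end{definition}

For convergent series this means that their common zero set contains no complex hypersurface through $I=0$.

\begin{theorem}\label{th: flows}
Let $h$ be convergent and coprime, and let $U$ be a neighborhood of $Z$ on which it is defined.
\begin{itemize}
\item[(a)] There is $\eps>0$ such that any commuting holomorphic $H_1,\ldots,H_m$ with $|H_\alpha-h_\alpha|<\eps$ on $U$ are normalizable.
\item[(b)] In the model {\rm(T)}, let $h$ be real and let $U$ be a real neighborhood. There are $L\in\mathbb N$ and $\eps>0$ such that any commuting real $C^\infty$ functions with $\|H_\alpha-h_\alpha\|_{C^L(U)}<\eps$ are normalizable by a $C^\infty$ map.
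\end{itemize}
The normalizing map is exact symplectic, is defined on a neighborhood independent of $H$, tends to the identity as $H\to h$, and is real if the data are real.
\end{theorem}

So no torus near $Z$ is destroyed, not even a resonant one.
\medskip

{\bf Example.} Let $h_1=\frac12\sum p_j^2$ and $h_2=\frac13\sum p_j^3$, where $p=p^0+I$ and the numbers $p_j^0$ are distinct and non-zero. This pair is coprime. Indeed, if $k$ has at least three non-zero entries, the quadric $\sum k_jp_j^2=0$ contains no hyperplane. Otherwise $\sum k_jp_j$ and $\sum k_jp_j^2$ do not both vanish at $p^0$.

Now suppose that $H_1=\frac12\sum p_j^2+V(x)$ has an integral which is a cubic polynomial in $p$ with leading term $\frac13\sum p_j^3$, all coefficients being periodic and analytic in $x$, possibly complex. After rescaling the momenta, Theorem \ref{th: flows} shows that $H_1$ is completely integrable near the torus $p=Rp^0$ for all large $R$. The substitution $(x,p)\mapsto(ix,-ip)$ brings the Toda lattice to this form, up to constant factors.
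\medskip

The next two theorems involve no smallness assumption. Write $h^{[M]}$ for the Taylor polynomial of $h$ of degree $M$. We say that $H$ \emph{has the formal normal form $h$} if for every $M$ there is a holomorphic symplectic change of coordinates near $Z$, preserving $Z$, after which all $H_\alpha-h_\alpha^{[M]}$ vanish on $Z$ to order $M$. Commuting Hamiltonians have a formal normal form in the two classical situations:
\begin{itemize}
\item in the model (P), if $H_\alpha=\la w_\alpha,I\ra+O(|z|^3)$ and $\max_\alpha|\la k,w_\alpha\ra|>0$ for all $k\in\Z^N\setminus\{0\}$;
\item in the model (T), if $H_\alpha=\la w_\alpha,I\ra+O(|I|^2)$ and $\max_\alpha|\la k,w_\alpha\ra|\ge\gamma|k|^{-\tau}$ for all such $k$ and some $\gamma,\tau>0$.
\end{itemize}
This is Birkhoff's construction. By commutativity, the lowest order terms of the mode $k$ in $H_1,\ldots,H_m$ are proportional to $\la k,w_1\ra,\ldots,\la k,w_m\ra$, so one transformation removes them all.

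\begin{theorem}\label{th: formal flows}
Commuting holomorphic Hamiltonians with a coprime formal normal form are normalizable.
\end{theorem}

Convergence of the normal form is not assumed. At an equilibrium, a jet of order four is usually enough, and resonances of higher order do no harm.

\begin{theorem}\label{th: four}
In the model {\rm(P)}, let the holomorphic Hamiltonians
\begin{equation}\label{eq: four}
H_\alpha=\la w_\alpha,I\ra+\tfrac12\la B_\alpha I,I\ra+O(|z|^5),\qquad \alpha=1,\ldots,m,
\end{equation}
with symmetric matrices $B_\alpha$, commute. Suppose that for every $k\in\R^N\setminus\{0\}$ orthogonal to all $w_\alpha$, the vectors $B_1k,\ldots,B_mk$ span a complex space of dimension at least two. Then $H_1,\ldots,H_m$ are normalizable.
\end{theorem}

Commuting Hamiltonians with quadratic parts $\la w_\alpha,I\ra$ can be brought to the form (\ref{eq: four}) whenever the $w_\alpha$ have no common resonance of order at most four. For $m=2$ and invertible $B_1$, the hypothesis says that no real eigenvector of $B_1^{-1}B_2$ is orthogonal to both $w_1$ and $w_2$. This is an open and dense condition on $(w_1,w_2,B_1,B_2)$. Thus one additional integral, in general position, forces the existence of $N-2$ more.

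The hypotheses cannot be omitted. For $N\ge3$, the function $H_2=I_N$ commutes with every Hamiltonian in the first $N-1$ degrees of freedom, integrable or not.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proofs in the continuous time case}
\label{sect: cont proofs}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

{\bf Approximate division.} For a tuple $a=(a_1,\ldots,a_m)$ of power series in $I$, let $\mult a$ be the smallest codimension of the ideal generated by the two components of $A\circ a|_\Pi$ in the ring of power series on $\Pi$. Here $\Pi\subset\C^N$ runs through the two-dimensional subspaces and $A:\C^m\to\C^2$ through the linear maps. We need two standard facts.
\begin{itemize}
\item[(M1)] $\mult a<\infty$ if and only if the $a_\alpha$ have no common non-invertible factor.
\item[(M2)] The condition $\mult a\le\mu$ depends only on the Taylor polynomial of $a$ of degree $\mu$, and is open.
\end{itemize}
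For (M1), a common factor clearly gives infinite codimension. If there is none and $a(0)=0$, then two generic linear combinations of the $a_\alpha$ are coprime. The quotient by them has dimension $N-2$, and $N-2$ generic linear forms reduce this dimension to zero. For (M2), Nakayama's lemma shows that an ideal $J$ has codimension at most $\mu$ if and only if $J+\mathfrak m^{\mu+1}$ has, where $\mathfrak m$ is the maximal ideal. The latter is a lower bound on the rank of a matrix.

An \emph{admissible family of order $\mu\ge1$} is a set $\cA$ of bounded holomorphic maps from a fixed ball around $0\in\C^N$ to $\C^m$, compact in the uniform norm, with $\mult a\le\mu$ for all $a\in\cA$. A holomorphic map $b$ on a domain $D$ is \emph{$c$-close to $\cA$} if $D\subset\{|I|<c\}$ and, for some $a\in\cA$, all derivatives of $b-a$ of orders $0,\ldots,\mu^2+1$ are bounded by $c$ on $D$. We write $D_\delta$ for the set of points of $D$ at distance greater than $\delta$ from the boundary, and $B(w,\eta)$ for the ball with center $w$ and radius $\eta$.

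In Lemmas \ref{lem: division}, \ref{lem: step} and Proposition \ref{prop: Newton}, the constants $C$ depend only on $\cA$, and the exponents $q$ depend \emph{only on $N,m,\mu$}. Both may increase from line to line.

\begin{lemma}\label{lem: division}
For each admissible family $\cA$ there is $c>0$ with the following property. Let $b$ be $c$-close to $\cA$ on a convex domain $D$. Let $f:D\to\C^m$ be holomorphic, with
\[
|f|\le\eps,\qquad |b_\alpha f_\beta-b_\beta f_\alpha|\le e\quad\text{for all }\alpha,\beta.
\]
Then for every $0<\delta<1$ there is a holomorphic function $g$ on $D_\delta$ such that
\[
|g|\le C\delta^{-q}\eps,\qquad |f-bg|\le C\delta^{-q}\min(e,\eps).
\]
\end{lemma}

{\em Proof.} By compactness and the Cauchy estimates, it suffices to treat maps $b$ close to a single $a\in\cA$. Since $b$ is bounded, we may assume $e\le C\eps$. If some $a_\alpha(0)\ne0$, take $c$ small and $g=f_\alpha/b_\alpha$.

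Let $a(0)=0$. Choose $A$ and $\Pi$ such that $\varphi=A\circ a|_\Pi$ has an isolated zero of multiplicity at most $\mu$. Its first component $\varphi_1$ then vanishes to order at most $\mu$. Choose unitary coordinates $(\zeta_1,\zeta_2,\zeta'')$ in which $\Pi=\{\zeta''=0\}$ and $\varphi_1(\zeta_1,0)$ vanishes to order at most $\mu$. Denote the first components of $Ab$ and $Af$ by $b'$ and $f'$.
\smallskip

{\em Step 1: lower bounds for $b$.} Suppose that $\phi:(\C^n,0)\to(\C^n,0)$ has an isolated zero of multiplicity $d$. Then there is a ball $V$ around $0$ such that every holomorphic $\psi$ sufficiently close to $\phi$ on $\overline V$ satisfies
\begin{equation}\label{eq: Loj}
|\psi(\zeta)|\ge C^{-1}|P_\psi(\zeta_n)|\qquad(\zeta\in V)
\end{equation}
for some monic polynomial $P_\psi$ of degree $d$. Indeed, by Rouch\'e's theorem, the equation $\psi(\zeta)=y$ has exactly $d$ solutions $\zeta^{(i)}\in V$, counted with multiplicities, for all $y$ in a fixed ball. The polynomial $P(y,X)=\prod_i(X-\zeta^{(i)}_n)$ has bounded coefficients, holomorphic in $y$, and $P(\psi(\zeta),\zeta_n)=0$. Hence (\ref{eq: Loj}) holds with $P_\psi=P(0,\cdot)$ where $|\psi|$ is small. Elsewhere it is trivial. Note also that, for $\rho<1$, a monic polynomial of degree at most $\mu$ has modulus at least $(\rho/5\mu)^\mu$ on some circle around $0$ with radius in $[\rho/2,\rho]$.

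Fix $w\in D$ and $0<\eta\le{\rm dist}(w,\partial D)$, so that $\eta\le c$. Write $I=w+\zeta$. Let $b^\sharp$ be the sum of $a$ and of the Taylor polynomial of $b-a$ at $w$ of degree $\mu^2$. Then
\[
|b-b^\sharp|\le C\eta^{\mu^2+1}\quad\text{on }B(w,\eta).
\]
Unlike $b$, the map $b^\sharp$ is defined on a ball of fixed size. There $\psi=Ab^\sharp|_{\zeta''=0}$ differs from $\varphi$ by at most $Cc$.

Apply (\ref{eq: Loj}) with $n=1$ to $\psi_1(\zeta_1,0)$. We get $\rho_1\in[\eta/4,\eta/2]$ such that $|\psi_1(\zeta_1,0)|\ge\eta^\mu/C$ for $|\zeta_1|=\rho_1$. A bound of this form persists for $|\zeta_2|\le\gamma_1\eta^\mu$, with a small constant $\gamma_1$. Next apply (\ref{eq: Loj}) with $n=2$ to $\psi$. We get $\rho_2\in[\gamma_1\eta^\mu/2,\gamma_1\eta^\mu]$ such that $|\psi|\ge\eta^{\mu^2}/C$ for $|\zeta_1|\le\rho_1$, $|\zeta_2|=\rho_2$. If $c$ is small, both bounds survive the replacement of $b^\sharp$ by $b$. They also survive a displacement $|\zeta''|\le\sigma$, where $\sigma=\gamma_2\eta^{\mu^2}$ and $\gamma_2$ is a small constant. Thus on the set
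\[
K=\{|\zeta_1|\le\rho_1,\ |\zeta_2|\le\rho_2,\ |\zeta''|\le\sigma\}\subset B(w,\eta)
\]
we have
\begin{equation}\label{eq: Hartogs}
|b'|\ge\sigma\quad\text{if }|\zeta_1|=\rho_1,\qquad |b|\ge\sigma\quad\text{if }|\zeta_2|=\rho_2 .
\end{equation}
We may assume $\sigma\le\rho_2\le\rho_1/2$. By the first inequality and the maximum principle, every holomorphic function $u$ on $B(w,\eta)$ satisfies
\begin{equation}\label{eq: cancel}
|u(w)|\le C\eta^{-\mu^2}\sup_{B(w,\eta)}|bu|.
\end{equation}

{\em Step 2: local division.} On the part of $K$ where $|\zeta_1|\le\rho_1/2$, define the holomorphic function
\[
g_w(\zeta)=\frac1{2\pi i}\oint_{|\xi|=\rho_1}\frac{f'}{b'}(\xi,\zeta_2,\zeta'')\,\frac{d\xi}{\xi-\zeta_1}.
\]
Then $|g_w|\le C\eps/\sigma$. We compare it with the smooth function $g_*=\sum_\beta\bar b_\beta f_\beta/|b|^2$, defined where $b\neq0$. One has
\[
f_\alpha-b_\alpha g_*=\sum_\beta\frac{\bar b_\beta(b_\beta f_\alpha-b_\alpha f_\beta)}{|b|^2},\qquad
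\bar\partial g_*=\sum_\alpha\frac{(f_\alpha-b_\alpha g_*)\,\bar\partial\bar b_\alpha}{|b|^2}.
\]
Fix $\zeta_2,\zeta''$ with $|\zeta_2|=\rho_2$. By (\ref{eq: Hartogs}), on the disc $|\zeta_1|\le\rho_1$ we have $|f-bg_*|\le Ce/\sigma$ and $|\bar\partial g_*|\le Ce/\sigma^3$. On its boundary, $|f'/b'-g_*|\le Ce/\sigma^2$. The Cauchy--Pompeiu formula for $g_*$ now gives $|g_w-g_*|\le Ce/\sigma^3$ for $|\zeta_1|\le\rho_1/2$. Therefore
\begin{equation}\label{eq: local}
|f-bg_w|\le Ce/\sigma^3
\end{equation}
for $|\zeta_2|=\rho_2$. But $f-bg_w$ is holomorphic. By the maximum principle in $\zeta_2$, inequality (\ref{eq: local}) holds on all of $B(w,\sigma)$, including the zeros of $b$.
\smallskip

{\em Step 3: gluing.} Take $\eta=\delta/2$. Cover $D_{\delta/2}$ by balls $B(w,\sigma/2)$ centered in $D_{\delta/2}$, with a subordinate partition of unity satisfying $\sum|d\chi_w|\le C/\sigma$. At a point $w''$ lying in two of these balls, apply (\ref{eq: cancel}) on $B(w'',\sigma/2)$ to $u=g_w-g_{w'}$. By (\ref{eq: local}), this gives $|g_w-g_{w'}|\le C\delta^{-q}e$. Hence $\widetilde g=\sum\chi_wg_w$ satisfies $|\bar\partial\widetilde g|\le C\delta^{-q}e$.

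The domain $D_{\delta/2}$ is convex and of bounded diameter. By H\"ormander's theorem \cite{H}, the equation $\bar\partial v=\bar\partial\widetilde g$ has a solution there with $\|v\|_{L^2}\le C\|\bar\partial\widetilde g\|_{L^2}$. On $D_\delta$, the interior estimate
\[
|v|\le C\big(\delta^{-N}\|v\|_{L^2}+\sup|\bar\partial v|\big)
\]
gives $|v|\le C\delta^{-q}e$. The function $g=\widetilde g-v$ has the required properties. \endpf

{\bf The Newton scheme.} For later use we allow the Hamiltonians to depend on a periodic multi-time $t\in(\C/\Z)^m$. The vector fields $\partial_{t_\alpha}+\{H_\alpha,\cdot\}$ commute if and only if the \emph{curvature}
\[
R_{\alpha\beta}=\partial_{t_\alpha}H_\beta-\partial_{t_\beta}H_\alpha+\{H_\alpha,H_\beta\}
\]
does not depend on $z$. If $E_\alpha$ is the momentum conjugate to $t_\alpha$, then $R_{\alpha\beta}=\{E_\alpha+H_\alpha,E_\beta+H_\beta\}$. The time-one map of a function $G(z,t)$ in this extended phase space preserves $t$. It induces exact symplectic maps $\Phi(t)$ of the $z$-space and transforms $E_\alpha+H_\alpha$ into $E_\alpha+H_\alpha^+(z,t)$. We call $H^+$ the transformed Hamiltonians; their curvature is $R\circ\Phi$. In the autonomous case one omits $t$, and sets $l=0$ below.

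In the model (P), put $u_j=(x_j-ip_j)/\sqrt2$ and $v_j=(x_j+ip_j)/\sqrt2$, so that $I_j=u_jv_j$. For $0<s\le1$, let $W=W(s,D)$ be the domain given by $I\in D$, $|\im t_\alpha|<s$, and
\[
|\im\theta_j|<s\quad\text{in (T)},\qquad |u_j|<s,\ |v_j|<s\quad\text{in (P)}.
\]
In (T) the domain $D$ is convex. In (P) it is a ball around $0$ of radius at most $s^2/2$. The domain $W_\delta=W(s-\delta,D_\delta)$ is of the same type, and lies at distance at least $\delta/C$ from the boundary of $W$.

For $\nu=(k,l)\in\Z^N\times\Z^m$ put
\[
e_\nu=e^{i\la k,\theta\ra+2\pi i\la l,t\ra}\quad\text{in (T)},\qquad
e_\nu=e^{2\pi i\la l,t\ra}\prod_{k_j>0}u_j^{k_j}\prod_{k_j<0}v_j^{-k_j}\quad\text{in (P)}.
\]
A holomorphic function on $W$ has an expansion $f=\sum f_\nu(I)e_\nu$, and
\begin{equation}\label{eq: Fourier}
\sup_D|f_\nu|\cdot\sup_W|e_\nu|\le\sup_W|f|,\qquad
\sup_{W_\delta}|e_\nu|\le e^{-\delta|\nu|}\sup_W|e_\nu|.
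\end{equation}
In (P) the expansion is a regrouped Taylor series in $u,v$. The first inequality holds there because, for any given $I\in D$ and each $j$, either one of $|u_j|,|v_j|$ can be taken arbitrarily close to $s$. In both models the operators $X_\alpha=\partial_{t_\alpha}+\{h_\alpha,\cdot\}$ annihilate functions of $I$, and
\[
X_\alpha e_\nu=i\,a_{\nu,\alpha}e_\nu,\qquad a_{\nu,\alpha}(I)=\la k,\omega_\alpha(I)\ra+2\pi l_\alpha .
\]
Fix an admissible family $\cA$ and the number $c$ from Lemma \ref{lem: division}. We call $h$ \emph{$c'$-regular on $D$} if for each $\nu\ne0$ there is a number $\tau_\nu\ge|\nu|$ such that $a_\nu/\tau_\nu$ is $c'$-close to $\cA$ on $D$. No bound on $h$ itself is required.

\begin{lemma}\label{lem: step}
Let $h$ be $c$-regular on $D$, and let $H_\alpha=h_\alpha+f_\alpha$ with $|f|\le\eps$ on $W$. Suppose that the $R_{\alpha\beta}$ differ from constants by at most $\kappa$ on $W$. Let $0<\delta<s$ and $C\delta^{-q}\eps\le\delta$. Then there is an exact symplectic $\Phi(t)$, mapping $W_\delta$ into $W$, which transforms $H_\alpha$ into $h_\alpha+f_{\alpha,0}(I)+f_\alpha^+$, where
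\[
|\Phi-\id|+|d\Phi-\id|\le C\delta^{-q}\eps,\qquad |f^+|\le C\delta^{-q}(\eps^2+\kappa)\qquad\text{on }W_\delta .
\]
If the data are real and $D$ is invariant under conjugation, then $\Phi$ is real.
\end{lemma}

{\em Proof.} We have $X_\alpha f_\beta-X_\beta f_\alpha=R_{\alpha\beta}-\{f_\alpha,f_\beta\}$. By the Cauchy estimates and (\ref{eq: Fourier}), for $\nu\ne0$,
\[
|a_{\nu,\alpha}f_{\beta,\nu}-a_{\nu,\beta}f_{\alpha,\nu}|\cdot\sup_{W_{\delta/5}}|e_\nu|\le C\delta^{-2}\eps^2+\kappa\quad\text{on }D_{\delta/5}.
\]
Apply Lemma \ref{lem: division} on $D_{\delta/5}$ to $b=a_\nu/\tau_\nu$ and to the vector $(f_{\alpha,\nu})_\alpha$. Let $g_\nu$ be the resulting function on $D_{2\delta/5}$, and put
\[
G=-i\sum_{\nu\ne0}\tau_\nu^{-1}g_\nu e_\nu,\qquad r_\alpha=f_\alpha-f_{\alpha,0}-X_\alpha G.
\]
Since $\tau_\nu\ge1$ and $\sum_\nu e^{-\delta|\nu|/5}\le C\delta^{-N-m}$, on $W_{2\delta/5}$ we get
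\[
|G|+|X_\alpha G|\le C\delta^{-q}\eps,\qquad |r_\alpha|\le C\delta^{-q}(\eps^2+\kappa).
\]
For real data, replace $G$ by the mean of $G(z,t)$ and $\overline{G(\bar z,\bar t)}$; the estimates are preserved. Let $\Phi^\xi$ be the flow of $G$, and $\Phi=\Phi^1$. Taylor's formula gives
\[
f_\alpha^+=r_\alpha+\int_0^1\big\{G,\,f_\alpha-(1-\xi)X_\alpha G\big\}\circ\Phi^\xi\,d\xi .
\]
The assertions follow from the Cauchy estimates. \endpf

\begin{proposition}\label{prop: Newton}
There are $q_*=q_*(N,m,\mu)\ge q+2$ and $c_*=c_*(\cA)>0$ with the following property. Let $r\le c_*$, let $h$ be $c/2$-regular on $B(0,r)$, and put $W=W(\sqrt{2r},B(0,r))$. Suppose that $H$ has constant curvature and $|H-h|\le\eps\le c_*r^{q_*}$ on $W$. Then there is an exact symplectic embedding $\Phi(t)$ of $W_{r/2}$ into $W$ which transforms all $H_\alpha$ into functions of $I$. It satisfies $|\Phi-\id|\le Cr^{-q}\eps$, its image contains $W_{3r/4}$, and it is real for real data.
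\end{proposition}

{\em Proof.} Put $q_*=q+\mu^2+3$, with $q$ from Lemma \ref{lem: step}. Apply that lemma repeatedly, with $\kappa=0$ and $\delta_n=2^{-n-3}r$, each time adding $f_{\alpha,0}$ to $h_\alpha$. The errors satisfy $\eps_{n+1}\le C\delta_n^{-q}\eps_n^2$. For small $c_*$, induction gives $\eps_n\le2^{-nq_*}\eps$, so the smallness hypothesis of the lemma holds at every step.

On the current domain, the derivatives of order at most $\mu^2+2$ of the accumulated change of $h$ are bounded by $C\sum_n\delta_n^{-\mu^2-2}\eps_n\le Cc_*$. Since $|k|\le\tau_\nu$, the integrable part stays $c$-regular, with the same $\tau_\nu$. So the induction continues.

As $\sum_n\delta_n^{-q}\eps_n\le Cr^{-q}\eps$, the compositions of the maps have bounded derivatives and converge uniformly on $W_{r/4}$. The limit is exact symplectic and transforms the $H_\alpha$ into functions of $I$. It is $C^1$-close to the identity, within $Cr^{-q}\eps\le Cc_*r^2$. This gives injectivity on $W_{r/2}$ and the claim about the image. \endpf

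{\em Proof of Theorem \ref{th: flows}.} Let $\cA$ consist of the maps $(\la k,\omega_\alpha\ra)_\alpha$ with $k\in\R^N$, $|k|=1$. By (M1), (M2) and compactness of the sphere, this family is admissible. With $\tau_k=|k|$, the system $h$ is $c/2$-regular on every small ball around $0$. Part (a) follows from Proposition \ref{prop: Newton}, with $r$ so small that $W\subset U$.

For (b) we use analytic smoothing. The argument applies verbatim to time-periodic Hamiltonians with constant curvature. By the Jackson--Moser--Zehnder lemma \cite{Sa}, there are linear operators $S_\delta$ taking bounded continuous functions on a real vector space to entire functions, preserving reality and periodicity, with this property for every $L$. If $|\im z|\le\delta$, then each derivative of $S_\delta f$ of order $j\le L$ at $z$ differs by at most $C_L\|f\|_{C^L}\delta^{L-j}$ from the value at $z$ of the Taylor polynomial of degree $L-j$, at $\re z$, of the same derivative of $f$.

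Fix a small $r$, and multiply $f=H-h$ by a cut-off function equal to $1$ for $|I|\le3r$. Put $\delta_n=2^{-n}r$ and $V_n=W(\delta_n,D^n)$, where $D^n$ is the complex $\delta_n$-neighborhood of the real ball of radius $r$. Then $V_{n+1}=(V_n)_{\delta_n/2}$. Put also
\[
V_n'=\{|\re I|<3r,\ |\im z|<C_0\delta_n\},\qquad H^{(n)}=h+S_{C_0\delta_n}f,
\]
with a large constant $C_0$ depending on the dimensions. Let $A_L=C_L\|f\|_{C^L}(1+\|f\|_{C^L})$, with $C_L$ enlarged as needed. The smoothing property gives $|H^{(0)}-h|\le A_L$ on $V_0'$ and $|H^{(n+1)}-H^{(n)}|\le A_L\delta_n^L$ on $V'_{n+1}$. It also shows that on $V_n'$ the curvature of $H^{(n)}$ is within $A_L\delta_n^{L-1}$ of the Taylor polynomial of the curvature of $H$, which is a constant.

Starting with $\Psi_0=\id$, we construct real exact symplectic maps $\Psi_n:V_n\to V_n'$ such that $H^{(n)}\circ\Psi_n$ is within $\eps_n$ of a $c$-regular system $h^{(n)}(I)$. Given $\Psi_n$, apply Lemma \ref{lem: step} to $H^{(n)}\circ\Psi_n$ with $\delta=\delta_n/2$, and set $\Psi_{n+1}=\Psi_n\circ\Phi$. As long as this real map is $C^1$-close to the identity, it sends $V_{n+1}$ into $V'_{n+1}$, and
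\begin{equation}\label{eq: smooth}
\eps_{n+1}\le C\delta_n^{-q}\big(\eps_n^2+A_L\delta_n^{L-1}\big)\qquad\text{for every }L\ge2.
\end{equation}
Take $L=q_*+q+1$. If $A_L$ is small, induction gives $\eps_n\le C(r)A_L\delta_n^{q_*}$. As in the proof of Proposition \ref{prop: Newton}, this maintains regularity, the smallness hypothesis and the $C^1$-closeness at every step. Moreover $\delta_n^{-q}\eps_n\to0$, so (\ref{eq: smooth}) yields $\eps_n=O(\delta_n^{L-q-1})$ for \emph{every} $L$. By the Cauchy estimates, $\Psi_n$ and $h^{(n)}$ converge in $C^\infty$ on the real domain $|I|<r$. The limit of $\Psi_n$ normalizes $H$. \endpf

{\em Proof of Theorem \ref{th: formal flows}.} By (M1), (M2) and compactness, the tuples $(\la k,\nabla h_\alpha\ra)_\alpha$ with $|k|=1$ have multiplicity at most some $\mu$. By (M2), the same bound holds for every $h^{[M]}$ with $M>\mu$. Hence the exponent $q_*$ does not depend on $M$. Fix $M>\max(\mu,2q_*)$, pass to the corresponding coordinates, and let $\cA$ be the family associated with $h^{[M]}$ as above. On $W(\sqrt{2r},B(0,r))$ we have $H-h^{[M]}=O(r^{M/2})$. For small $r$ this is less than $c_*r^{q_*}$, and Proposition \ref{prop: Newton} applies. \endpf

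{\em Proof of Theorem \ref{th: four}.} The functions $\rho^{-4}H_\alpha(\rho z)$ commute. On bounded sets they differ by $O(\rho)$ from
\[
h_\alpha=\rho^{-2}\la w_\alpha,I\ra+\tfrac12\la B_\alpha I,I\ra .
\]
Let $\cA$ consist of the affine maps
\begin{equation}\label{eq: affine}
I\mapsto\big(y_\alpha+\la B_\alpha k',I\ra\big)_\alpha,\qquad y\in\C^m,\quad k'\in\R^N,\quad \max(|y|,|k'|)=1,
\end{equation}
with $k'$ orthogonal to all $w_\alpha$. Each of them either is non-zero at $0$ or has rank at least two. So $\cA$ is admissible of order one, and it does not depend on $\rho$.

Put $\tau_k=\max\big(|k|,\rho^{-2}|(\la k,w_\alpha\ra)_\alpha|\big)$. Then $a_k/\tau_k$ has the form (\ref{eq: affine}) with $k'=k/\tau_k$, and $|\la k',w_\alpha\ra|\le\rho^2$. By compactness, its distance from $\cA$ tends to zero with $\rho$, uniformly in $k$. Thus Proposition \ref{prop: Newton} applies with a fixed small $r$ and all sufficiently small $\rho$. \endpf

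%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Main results in the discrete time case}
\label{sect: discr results}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $T_\alpha$ be the time-one map of $h_\alpha(I)$. In the model (T) it reads
\[
T_\alpha(\theta,I)=(\theta+\omega_\alpha(I),I),
\]
and we assume there that the $\omega_\alpha(0)$ are real, so that $Z$ is invariant. Symplectic maps $F_1,\ldots,F_m$ \emph{commute} if $F_\alpha\circ F_\beta=F_\beta\circ F_\alpha$ wherever both sides are defined. They are \emph{normalizable} if one symplectic diffeomorphism $\Phi$ between neighborhoods of $Z$ conjugates them to the time-one maps of some functions $h_\alpha^*(I)$. Again, the functions $I_j\circ\Phi^{-1}$ are then $N$ independent common integrals in involution.

Resonances of maps are given by $\la k,\omega_\alpha\ra\in2\pi\Z$, so the hypothesis has to allow for additive constants.

\begin{definition}
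We call $h$ \emph{strongly coprime} if, for all $k\in\R^N\setminus\{0\}$ and $l\in\R^m$, the series $\la k,\omega_\alpha(I)\ra+2\pi l_\alpha$, $\alpha=1,\ldots,m$, have no common non-invertible factor.
\end{definition}

For real analytic $h$, this says that the functions $\la k,\omega_\alpha\ra$ are not all constant on a complex hypersurface through $0$.

\begin{theorem}\label{th: maps}
Let $h$ be convergent and strongly coprime, and let $U$ be a neighborhood of $Z$ on which it is defined.
\begin{itemize}
\item[(a)] There is $\eps>0$ such that any commuting holomorphic exact symplectic maps $F_1,\ldots,F_m$ with $|F_\alpha-T_\alpha|<\eps$ on $U$ are normalizable.
\item[(b)] In the model {\rm(T)}, let $h$ be real and let $U$ be a real neighborhood. There are $L\in\mathbb N$ and $\eps>0$ such that any commuting $C^\infty$ exact symplectic maps with $\|F_\alpha-T_\alpha\|_{C^L(U)}<\eps$ are normalizable by a $C^\infty$ map.
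\end{itemize}
The normalizing map has the properties listed in Theorem \ref{th: flows}.
\end{theorem}

The maps defined in \cite{S} by a discrete Lagrangian 1-form are exact symplectic. Up to a sign convention, $F_\alpha^*\vartheta-\vartheta=d\Lambda_\alpha$, where the Lagrangian $\Lambda_\alpha$ is regarded as a function on the phase space. The failure of the 1-form to be closed on solutions is measured by the constants
\[
\ell_{\alpha\beta}=\Lambda_\alpha+\Lambda_\beta\circ F_\alpha-\Lambda_\alpha\circ F_\beta-\Lambda_\beta .
\]
An exact symplectic conjugation changes $\Lambda_\alpha$ by a term $S\circ F_\alpha-S$, which drops out. For normalized maps, $\Lambda_\alpha$ is a function of $I$ up to such a term. So, in the situation of Theorem \ref{th: maps}, consistency of the multi-time Euler--Lagrange equations implies both Liouville integrability and the closure relation $\ell_{\alpha\beta}=0$.

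Formal normal forms of maps are defined as for flows: for each $M$, in suitable coordinates, $F_\alpha$ agrees to order $M$ on $Z$ with the time-one map of $h_\alpha^{[M]}$. Birkhoff's construction provides them under the conditions of Section \ref{sect: cont results}, with $e^{i\la k,w_\alpha\ra}-1$ in place of $\la k,w_\alpha\ra$. Here $w_\alpha$ is the rotation vector of the linear part of $F_\alpha$ in (P), and of the translation $F_\alpha|_Z$ in (T).

\begin{theorem}\label{th: formal maps}
Commuting holomorphic symplectic maps with a strongly coprime formal normal form are normalizable.
\end{theorem}

{\bf Example.} Let $m=2$, and suppose that the Hesse matrix $B_1$ of $h_1$ at $0$ is invertible. Then the level set $\Sigma_k$ of $\la k,\omega_1\ra$ through $0$ is a smooth hypersurface. Strong coprimality can fail only if $\la k,\omega_2\ra$ is constant on some $\Sigma_k$. To first and second order, this requires
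\[
B_2k=\kappa B_1k,\qquad d^3(h_2-\kappa h_1)(0)(k,v,v)=0\quad\text{whenever }\la B_1k,v\ra=0,
\]
for some $\kappa$. Generically $B_1^{-1}B_2$ has $N$ eigenlines and the second condition fails on each of them. So Theorem \ref{th: formal maps} applies to two commuting maps at a non-resonant fixed point whenever the 3-jets of $h_1,h_2$ are generic.

In fact the exceptional pairs have infinite codimension. For a given $k$, constancy on $\Sigma_k$ up to order $d$ imposes at least $d$ independent linear conditions on $h_2$, whereas the direction of $k$ has only $N-1$ parameters.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proofs in the discrete time case}
\label{sect: discr proofs}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We extend the discrete multi-time $\Z^m$ to $\R^m$ and then use Proposition \ref{prop: Newton}.

\begin{lemma}\label{lem: suspension}
Let $h$ be bounded and holomorphic on a ball around $0$, and let $U$ be a neighborhood of $Z$. Let $F_\alpha$ be commuting holomorphic exact symplectic maps with $|F_\alpha-T_\alpha|\le\eps\le\eps_0$ on $U$. Then there exist
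\begin{itemize}
\item holomorphic Hamiltonians $H_\alpha(z,t)$ on $U'\times\{|\im t|<s_0\}$, $\Z^m$-periodic in $t$, with constant curvature and $|H_\alpha-h_\alpha|\le C\eps$,
\item an exact symplectic map $\psi$ on $U'$ with $|\psi-\id|\le C\eps$,
\end{itemize}
such that the evolution under $H_\alpha$ from $t=0$ to the $\alpha$-th unit vector is $\psi\circ F_\alpha\circ\psi^{-1}$, for all trajectories staying in $U'$. The neighborhood $U'$ of $Z$ and the positive numbers $\eps_0,s_0,C$ depend only on $U$, the ball and the bound on $h$. Real data give real $H,\psi$.

The same holds for real $C^\infty$ maps in the model {\rm(T)}, with real $t$ and with estimates in $C^L$-norms, at the cost of finitely many derivatives.
\end{lemma}

{\em Proof.} We shrink domains finitely many times, always by amounts independent of $F$.
\smallskip

{\em Step 1: a cocycle.} Let $T^t$ be the time-one map of $\sum t_\alpha h_\alpha$, and let $F^n=F_1^{n_1}\circ\cdots\circ F_m^{n_m}$ for $n\in\Z^m$. Cover $\R^m/\Z^m$ by finitely many small open cubes, and thicken them slightly in the imaginary directions to sets $Q_a$. Choose a lift $t^a\in\C^m$ of $t$ on each $Q_a$, with $0\in Q_0$ lifted to $0$. On $Q_a\cap Q_b$ the difference $t^a-t^b$ is a constant integer vector. Put
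\[
g_{ba}(t)=T^{t^b}\circ F^{t^a-t^b}\circ T^{-t^a}.
\]
These maps are exact symplectic, holomorphic in $(z,t)$, and $O(\eps)$-close to the identity on a fixed neighborhood of $Z$. Commutativity gives $g_{cb}\circ g_{ba}=g_{ca}$. The maps $(z,t)\mapsto(g_{ba}(t)z,t)$ preserve the commuting vector fields $X_\alpha=\partial_{t_\alpha}+\{h_\alpha,\cdot\}$, whose integral manifolds are $z=T^{t^a}z_a$ with constant $z_a$. We look for exact symplectic maps $\varphi_a(t)=\id+O(\eps)$, holomorphic in $(z,t)$, such that
\begin{equation}\label{eq: split}
\varphi_b\circ g_{ba}=\varphi_a .
\end{equation}

{\em Step 2: a holomorphic solution.} Take a partition of unity $\chi_b(\re t)$ subordinate to the cover. The maps
\[
\varphi^0_a(t)z=z+\sum_b\chi_b(\re t)\big(g_{ba}(t)z-z\big)
\]
solve (\ref{eq: split}), and are $O(\eps)$-close to the identity in each $C^j$-norm. Push the standard complex structure forward by $(z,t)\mapsto(\varphi_a^0(t)z,t)$. Since the $g_{ba}$ are holomorphic, the results agree on overlaps. They define an integrable complex structure $J$, $O(\eps)$-close to the standard one, near the closure of a fixed domain $Y=\{\varrho<\varrho_0\}$. Here
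\[
\varrho=|\im\theta|^2+|I|^2+|\im t|^2\quad\text{in (T)},\qquad \varrho=|z|^2+|\im t|^2\quad\text{in (P)}.
\]
For small $\eps$, the function $\varrho$ is strictly plurisubharmonic for $J$. So $(Y,J)$ is Stein, and $\Omega=i\partial_J\bar\partial_J\varrho$ is a K\"ahler metric, uniformly equivalent to the flat one and of uniformly bounded curvature. Choose a constant $A$ with $A\Omega+{\rm Ric}\,\Omega\ge\Omega$. H\"ormander's theorem for Stein manifolds \cite{H}, \cite[Ch.~VIII]{D}, with the weight $e^{-A\varrho}$, solves $\bar\partial_Jv=\beta$ for each $\bar\partial_J$-closed $(0,1)$-form $\beta\in L^2$, with $\|v\|_{L^2}\le C\|\beta\|_{L^2}$.

Apply this to the components of $\bar\partial_Jz=O(\eps)$. These are single-valued forms even for the angles. We get a vector function $v$ such that $z-v$ is $J$-holomorphic. For real data we symmetrize $v$ under conjugation. The maps $\varphi^1_a=(\id-v)\circ\varphi_a^0$ solve (\ref{eq: split}) and are holomorphic in $(z,t)$. They are $O(\eps)$-close to the identity in $L^2$, hence uniformly on smaller domains.
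\smallskip

{\em Step 3: an exact symplectic solution.} For a 1-form $\gamma$ near $Z$, define a function $\mathcal P\gamma$ as follows. In (P), integrate $\gamma$ along the segment from $0$ to $z$. In (T), integrate along the segment from $(\theta,0)$ to $(\theta,I)$ and add $\sum_{k\ne0}\la k,\gamma_k\ra e^{i\la k,\theta\ra}/(i|k|^2)$, where $\gamma_k$ are the Fourier coefficients of $\gamma|_Z$. The operator $\mathcal P$ is linear, is bounded after shrinking the domain, and satisfies $d\mathcal P\gamma=\gamma$ for exact $\gamma$.

For fixed $t$, put $\gamma_a=(\varphi_a^1)_*\vartheta-\vartheta$. Since the $g_{ba}$ are exact symplectic, $\gamma_a-\gamma_b$ is exact. Therefore $\gamma=\gamma_a-d\mathcal P\gamma_a$ does not depend on $a$. It is $O(\eps)$, holomorphic and periodic in $t$. Following Moser's path method, define vector fields $V_\xi$ by
\[
\iota_{V_\xi}d(\vartheta+\xi\gamma)=-\gamma,\qquad 0\le\xi\le1 .
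\]
Their flow from $\xi=0$ to $\xi=1$ is a map $\Theta(t)=\id+O(\eps)$ for which $\Theta^*(\vartheta+\gamma)-\vartheta$ is exact. The maps $\varphi_a=\Theta^{-1}\circ\varphi_a^1$ are exact symplectic and solve (\ref{eq: split}).
\smallskip

{\em Step 4: the Hamiltonians.} By (\ref{eq: split}), the push-forward of $X_\alpha$ under $\varphi_a$ does not depend on $a$. The $t$-derivatives of a family of exact symplectic maps are Hamiltonian vector fields. So this push-forward equals $\partial_{t_\alpha}+\{H_\alpha,\cdot\}$. We fix $H_\alpha$ by requiring $H_\alpha=h_\alpha$ at a base point of $Z$ for all $t$. Then $H_\alpha$ is periodic in $t$ and equals $h_\alpha+O(\eps)$.

The vector fields commute, so the curvature depends on $t$ only. It is $O(\eps)$, and by the Jacobi identity it is a closed 2-form on the torus of times. Expanding in Fourier series, we write it as a constant form plus the differential of a periodic 1-form of size $O(\eps)$. Subtracting the coefficients of this 1-form from the $H_\alpha$ makes the curvature constant.

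Finally, follow a trajectory once around the $\alpha$-th circle of times. In the chart $a$ it is $z=T^{t^a}z_a$, and a change of charts replaces $z_a$ by $z_b=F^{t^a-t^b}z_a$. The vectors $t^a-t^b$ encountered add up to the $\alpha$-th unit vector. Hence $z_0$ is replaced by $F_\alpha z_0$, and we may take $\psi=\varphi_0(0)$.

In the smooth case one takes $\varphi_a^1=\varphi_a^0$, and the other steps are unchanged. \endpf

{\em Proof of Theorem \ref{th: maps}.} Let $\cA$ consist of the maps $(\la k,\omega_\alpha\ra+2\pi l_\alpha)_\alpha$, with $(k,l)$ in the unit sphere of $\R^N\times\R^m$. Those with $k=0$ are non-zero constants. By strong coprimality, (M1) and (M2), the family is admissible. With $\tau_\nu=|\nu|$, the system $h$ is $c/2$-regular on small balls.

Apply Lemma \ref{lem: suspension}, and then Proposition \ref{prop: Newton} with a fixed small $r$. In case (b), use the smoothing argument from the proof of Theorem \ref{th: flows}(b) instead. We obtain a periodic $\Phi(t)$ transforming the $H_\alpha$ into functions $h^*_\alpha(I)$ close to $h_\alpha$. For small $\eps$, the trajectories of $h_\alpha^*$ starting in a fixed small neighborhood of $Z$ stay in the domain of $\Phi$ up to time one. Since $\Phi$ is periodic, $\psi^{-1}\circ\Phi(0)$ conjugates each $F_\alpha$ to the time-one map of $h^*_\alpha$. \endpf

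{\em Proof of Theorem \ref{th: formal maps}.} As in the proof of Theorem \ref{th: formal flows}, the families $\cA$ associated with $h^{[M]}$ are admissible, of one order $\mu$, for all $M>\mu$. Fix $M>\max(\mu,2q_*)$ and pass to the corresponding coordinates. We may assume $h(0)=0$. The maps are exact symplectic, because $Z$ is invariant and $\vartheta|_Z=0$.

Rescale by $z\mapsto\sqrt r\,z$ in (P), and by $I\mapsto rI$ in (T). Then $h^{[M]}$ is replaced by $h^{[M]}(rI)/r$, which is bounded on the unit ball uniformly in $r$. The rescaled maps differ from its time-one maps by $O(r^{(M-1)/2})$ on a fixed neighborhood of $Z$. Apply Lemma \ref{lem: suspension} and scale back. We get Hamiltonians with constant curvature and $H-h^{[M]}=O(r^{M/2})$ on $W(\sqrt{2\gamma r},B(0,\gamma r))$, where $\gamma>0$ does not depend on $r$.

For small $r$, Proposition \ref{prop: Newton} applies with the radius $\gamma r$, and $\nabla h_\alpha^*=\omega_\alpha(0)+O(r)$. So the end of the previous proof is valid on a neighborhood of $Z$ whose width is at least a constant times $r$. The maps $\psi$ and $\Phi(0)$ move points by $o(r)$. Hence the image of this neighborhood contains $Z$. \endpf

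%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Example: the Toda lattice and its B\"acklund transformations}
\label{sect: Toda}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Consider the real periodic Toda lattice with $n\ge3$ particles. Its first two Hamiltonians are
\[
H_1=\frac12\sum_jp_j^2+\sum_je^{x_{j+1}-x_j},\qquad
H_2=\frac13\sum_jp_j^3+\sum_je^{x_{j+1}-x_j}(p_j+p_{j+1}).
\]
Its B\"acklund transformations $F_\lambda:(x,p)\mapsto(\widetilde x,\widetilde p)$, see \cite{KS,S}, are given by
\begin{equation}\label{eq: BT}
p_j=\frac{e^{\widetilde x_j-x_j}-1}{\lambda}+\lambda e^{x_j-\widetilde x_{j-1}},\qquad
\widetilde p_j=\frac{e^{\widetilde x_j-x_j}-1}{\lambda}+\lambda e^{x_{j+1}-\widetilde x_j}.
\end{equation}
We take the branch which tends to the identity as $\lambda\to0$. We set $\sum p_j=0$ and factor out the common shift of the $x_j$, which leaves $N=n-1$ degrees of freedom. Near a regular Liouville torus, action-angle variables put us in the model (T).

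\begin{theorem}\label{th: Toda}
At all regular Liouville tori outside a proper analytic subset, the pair $(H_1,H_2)$ is strongly coprime. At each such torus, $F_\lambda$ and $F_{\lambda'}$ are the time-one maps of a strongly coprime pair, for all sufficiently small distinct non-zero real $\lambda,\lambda'$.
\end{theorem}

By Theorems \ref{th: flows} and \ref{th: maps}, every small perturbation of these two Hamiltonians, or exact symplectic perturbation of these two maps, which preserves commutativity is completely integrable near such a torus. This holds for any number of particles, and no Lax representation of the perturbed system is assumed.

We recall the action variables from \cite{FM,HK}. The polynomial
\[
\Delta(\zeta)={\rm tr}\,(L_n\cdots L_1)=\zeta^n-H_1\zeta^{n-2}-H_2\zeta^{n-3}+\cdots,\qquad
L_j=\begin{pmatrix}\zeta-p_j&e^{x_j}\\-e^{-x_j}&0\end{pmatrix},
\]
is preserved by the flows and by $F_\lambda$. Regular tori correspond to those $\Delta$ for which $y^2=\Delta^2-4$ has $2n$ simple real zeros. They form a connected set, whose closure contains the polynomial $\Delta_0$ of the equilibrium, given by $\Delta_0(2\cos\xi)=2\cos n\xi$. Each of the $N$ bounded intervals where $\Delta^2>4$ contains one simple zero $\zeta_j$ of $\Delta'$. Let $\Gamma_j$ be a loop around this interval. Tangent vectors to the space of tori are polynomials $Q=\delta\Delta$ of degree less than $N$, and, up to non-zero constant factors,
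\begin{equation}\label{eq: actions}
dI_j(Q)=\oint_{\Gamma_j}\frac{Q\,d\zeta}{y}.
\end{equation}
These periods determine $Q$. This remains true near $\Delta_0$, where the intervals collapse and the periods become residues.
\medskip

{\em Proof of Theorem \ref{th: Toda}. Step 1: the Hesse matrices.} Let $c_1(Q)$ and $c_2(Q)$ be the coefficients of $\zeta^{N-1}$ and $\zeta^{N-2}$ in $Q$, so that $dH_s=-c_s$ for $s=1,2$. For a differential $\eta$, let $[\eta]$ be the polynomial of degree less than $N$ such that $[\eta]\,d\zeta/y$ has the same $\Gamma_j$-periods as $\eta$.

By (\ref{eq: actions}), a constant vector $k$ in the space of actions is represented by a polynomial $P$, depending on $\Delta$, such that $P\,d\zeta/y$ has constant periods. We have $\la k,\omega_s\ra=-c_s(P)$. Differentiating the periods in the direction $Q$ gives $\delta P=[PQ\Delta\,d\zeta/y^3]$. Hence
\[
d\la k,\omega_s\ra(Q)=-\ell_s(PQ),\qquad\text{where}\quad \ell_s(R)=c_s\big([R\Delta\,d\zeta/y^3]\big),\quad\deg R\le2N-2 .
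\]
If $R=A\Delta'$, then $R\Delta\,d\zeta/y^3=-A\,d(1/y)$ has the same periods as $A'd\zeta/y$. For a polynomial $A$ we have $\deg A'\le N-3$, so that $\ell_s(R)=0$. Consequently there are numbers $b_{s,j}$, analytic in $\Delta$, such that
\begin{equation}\label{eq: Hess}
\ell_s(R)=\sum_{j=1}^Nb_{s,j}R(\zeta_j).
\end{equation}
Taking $A=1/(\zeta-\zeta_j)$, we find
\[
b_{s,j}\,\Delta''(\zeta_j)=-c_s([\eta_j]),\qquad \eta_j=\frac{d\zeta}{(\zeta-\zeta_j)^2y}.
\]

{\em Step 2: the equilibrium.} At $\Delta_0$, put $\zeta=2\cos\xi$. Then $y=2i\sin n\xi$, and $\zeta_j=2\cos\xi_j$ with $\xi_j=\pi j/n$. The functions $\phi_s=2i\sin s\xi$, $s=1,2$, satisfy
\[
\phi_s/y=n\zeta^{s-1}/\Delta_0'=\zeta^{s-1-N}\big(1+O(\zeta^{-2})\big).
\]
By the residue theorem, $c_s([\eta])=\sum_l\phi_s(\xi_l)\Res_{\zeta_l}\eta$, and also $\sum_l\Res_{\zeta_l}\phi_s\eta_j=0$. The poles of $\eta_j$ at $\zeta_l$, $l\neq j$, are simple. Subtracting, we get
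\[
c_s([\eta_j])=\Res_{\zeta_j}\big(\phi_s(\xi_j)-\phi_s\big)\eta_j .
\]
In the local coordinate $\tau=\xi-\xi_j$ we have $\eta_j=C_j(\tau^{-3}+O(\tau^{-1}))\,d\tau$ with $C_j\ne0$. This is because $d\zeta/(\zeta-\zeta_j)^2$ has no residue and $y$ is odd in $\tau$. Therefore $c_s([\eta_j])=iC_js^2\sin s\xi_j$, so that
\[
b_{1,j}\ne0,\qquad b_{2,j}/b_{1,j}=8\cos\xi_j .
\]
Thus the $N$ vectors $(b_{1,j},b_{2,j})$ are pairwise linearly independent at $\Delta_0$. By analyticity, they are so at all regular tori outside a proper analytic subset. Fix such a torus.
\smallskip

{\em Step 3: no common hypersurface.} Suppose that $k\ne0$ and that $c_1(P)$, $c_2(P)$ are constant on a complex hypersurface $\Sigma$ through the chosen torus. We work near a smooth point of $\Sigma$ close to this torus. The differentials of $c_1(P)$ and $c_2(P)$ are linearly dependent along $\Sigma$. The values $Q(\zeta_j)$ are coordinates of $Q$. By (\ref{eq: Hess}) and pairwise independence, it follows that $P(\zeta_j)\ne0$ for exactly one $j$. Hence $P$ is a non-zero multiple of $\Delta'/(\zeta-\zeta_j)$, and the tangent space of $\Sigma$ is $\{Q:Q(\zeta_j)=0\}$.

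Since $\Delta'$ has no term of degree $N-1$, we get $\zeta_j=c_2(P)/c_1(P)$, which is constant on $\Sigma$. Differentiating $\Delta'(\zeta_j)=0$ along $\Sigma$, we find $Q'(\zeta_j)=0$ for all tangent vectors $Q$. The tangent vector $Q=\zeta-\zeta_j$ gives a contradiction. So $(H_1,H_2)$ is strongly coprime.
\smallskip

{\em Step 4: the maps.} Near the torus, $F_\lambda$ is analytic in $\lambda$, is symplectic and preserves the actions. So it is the time-one map of a function $h_\lambda(I)$, analytic in $\lambda$, with $h_0=0$. With $a_j=e^{x_{j+1}-x_j}$, equations (\ref{eq: BT}) give
\begin{align*}
\widetilde x_j&=x_j+\lambda p_j-\lambda^2\big(\tfrac12p_j^2+a_{j-1}\big)+O(\lambda^3),\\
\widetilde p_j&=p_j+\lambda(a_j-a_{j-1})-\lambda^2(a_jp_j-a_{j-1}p_{j-1})+O(\lambda^3).
\end{align*}
The time-one map of $\lambda H_1-\frac12\lambda^2H_2$ has the same expansion. Thus, up to a constant, $h_\lambda=\lambda H_1-\frac12\lambda^2H_2+O(\lambda^3)$. As $\lambda,\lambda'\to0$,
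\[
\frac{h_\lambda}{\lambda}\to H_1,\qquad
\frac{2}{\lambda'-\lambda}\Big(\frac{h_\lambda}{\lambda}-\frac{h_{\lambda'}}{\lambda'}\Big)\to H_2 .
\]
Strong coprimality is an open condition, by (M1), (M2) and compactness. It is also invariant under invertible real linear combinations of the two functions. This proves the second assertion. \endpf

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Conclusions}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We have shown that a two-dimensional multi-time is generically enough for Liouville integrability near an invariant torus or a fixed point, in continuous and in discrete time. In this setting, the use of commutativity as a definition of integrability is justified by a theorem.

The results are local, and we do not know when the integrals extend to the whole phase space or come from a Lax representation. We also do not claim that coprimality is necessary. It would be interesting to describe the non-integrable commuting systems whose normal forms violate it, and to decide whether they all arise from symmetries and direct products.

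\end{document}
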